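\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\id}{\operatorname{id}}

\title{Smooth Vacuum Spacetimes with Onset at a Horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The vacuum Einstein equations are considered with data prescribed on a non-degenerate horizon. The data are a Riemannian manifold and a unit Killing field, and they lead to a quasilinear wave system which degenerates at the initial time. For horizons of general topology, solutions have so far been obtained for analytic data in four dimensions, and otherwise only as formal series. It is shown here that all smooth data have a smooth development, in every dimension and for every cosmological constant. For compact horizons it is unique without any symmetry assumption. This classifies the smooth vacuum spacetimes with a compact non-degenerate past Cauchy horizon. The horizon can always be attached in exactly two ways and, in dimension at least four, the development is future geodesically complete if the cosmological constant is large enough.
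\end{abstract}

\section{Introduction}
In this paper we study solutions of the vacuum Einstein equations whose evolution begins at a horizon. The Taub--NUT and Misner spacetimes are the classical examples. Their globally hyperbolic region is bounded by a compact null hypersurface, across which the metric extends smoothly while determinism is lost. Such spacetimes are the standard exceptions to strong cosmic censorship, and one would like to know all of them. The necessary conditions are well understood. A compact vacuum Cauchy horizon is smooth (\cite{La,Mi}), and its surface gravity can be normalized to a non-zero constant as soon as one generator is incomplete (\cite{RB,GM}). It is then called non-degenerate, and the spacetime has a Killing field (\cite{PR}, extending \cite{MI,FRW}).

The converse problem, that of constructing the spacetime from its horizon, goes back to Moncrief \cite{M82,M84}, who solved it in four dimensions for analytic data on circle bundles. Kr\"oncke and Petersen \cite{KP} identified the geometric data of the problem and showed that they determine the Taylor series of the metric at a Killing horizon. They obtained a one-to-one correspondence between analytic data and analytic four dimensional vacuum spacetimes. For smooth data their metric is vacuum only to infinite order at the horizon. Mars and S\'anchez-P\'erez \cite{MS} extended this formal result to all dimensions and all cosmological constants. Exact solutions for smooth data are available under Gowdy symmetry (\cite{BH}) and for horizons with a global cross-section. The latter can be completed to bifurcate horizons, to which Rendall's theorem applies (\cite{RW,Re,FRW,MPS}). A compact horizon, however, need not have a cross-section, its generators need not close, and its domain of dependence is in general the horizon itself. Petersen \cite{P} developed a theory of linear and of scalar semilinear wave equations on a given spacetime with such a horizon. It does not cover the Einstein equations, in which the degenerating metric is itself the unknown.

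Following \cite{KP}, a \emph{data set} $(\cH,\sigma,V)$ is a smooth connected Riemannian manifold of dimension $n\geq2$, without boundary, together with a Killing field $V$ of unit length. It is \emph{closed} if $\cH$ is compact. Set
$$
\omega=\sigma(V,\cdot)\, ,\qquad \gamma=\sigma-\omega^2\, .
$$
The unknown is a smooth Lorentzian manifold $(M,g)$ with boundary $\partial M=\cH$ satisfying
\begin{alignat}{2}
\Ric(g)&=\lambda g &\qquad&\text{in }M\, ,\label{e1}\\
g(X,Y)&=\gamma(X,Y)&&\text{for }X,Y\in T\cH\, ,\label{e2}\\
\nabla_XV&=\omega(X)V&&\text{for }X\in T\cH\, ,\label{e3}\\
g(V,N)&<0&&\text{for inward pointing }N\, .\label{e4}
\end{alignat}
The cosmological constant is $(n-1)\lambda/2$. By \eqref{e2} the boundary is null with generator $V$, by \eqref{e3} its surface gravity is one, and \eqref{e4} places $M$ to its future. A solution is called a \emph{development} of the data, and a \emph{Killing development} if $V$ extends to a Killing field near $\cH$. Two developments are \emph{equivalent} if neighborhoods of $\cH$ in them are related by an isometry which is the identity on $\cH$. In suitable coordinates on $[0,\infty)\times\cH$, the leading part of any development is
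\begin{equation}\label{g0}
g_0=-2\,\omega\,dt+2t\,\omega^2+\gamma\, .
\end{equation}
The slices $t=const>0$ are spacelike, but they collapse along $V$, and only along $V$, as $t\to0$.

The main result, Theorem \ref{main}, states that every smooth data set has a Killing development, that it is unique up to equivalence, and that closed data have no other development. The correspondence of \cite{KP} therefore holds on the future side of the horizon without analyticity, for all $n$ and $\lambda$. Two global results follow for closed data. The maximal globally hyperbolic development determines $(\cH,\sigma,\pm V)$ and has exactly two past horizons (Theorem \ref{two}), as was known for Taub--NUT (\cite{CI,C10}). If $n\geq3$ and $\lambda$ is large enough, depending on the data, it is future causally geodesically complete (Theorem \ref{complete}).

The plan of the existence proof, a formal solution followed by a rapidly vanishing correction in wave gauge, is familiar from other singular problems (see \cite{H} for instance). Section 2 fixes the gauges and the class of metrics. Section 3 contains the formal theory and an existence theorem for degenerate quasilinear wave systems, with estimates independent of the size of $\cH$. Section 4 deals with the cosmological time, and the main results are proved in the last section.

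\section{Preliminaries and Setting}
All objects are smooth up to the boundary, and products of one-forms are symmetric products. Tensors on $\cH$ and the flow $\phi_s$ of $V$ are extended to $[0,\infty)\times\cH$ by the product structure. The letters $X,Y$ denote vectors tangent to the factor $\cH$. A tensor is \emph{invariant} if its Lie derivative along $V$ vanishes, and $u=O(t^\infty)$ means that $u$ vanishes to infinite order at $t=0$. We fix a smooth cut-off $\zeta$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$.

Suppose that $\nabla_VV=V$ and that $t$ is a boundary defining function with $\nabla t=\mp V$ on $\cH$. Then $\nabla\bigl(g^{-1}(dt,dt)\bigr)=2\nabla_{\nabla t}\nabla t=2V$ on $\cH$, so that
\begin{equation}\label{lapse}
g^{-1}(dt,dt)=\mp2t+O(t^2)\, .
\end{equation}
The following known lemma (cf.\ \cite{PR,KP}) shows that \eqref{e1}--\eqref{e4} describes every compact non-degenerate horizon.

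\begin{lem}\label{nec}
Let $(M,g)$ solve \eqref{e1} and have no closed timelike curves in its interior. Let its boundary $\cH$ be compact, connected and null, with a nowhere vanishing generator $V$ such that $\nabla_VV=V$. Then $V$ is unique, and $(M,g)$ is a development of a unique data set on $\cH$.
\end{lem}
\begin{proof}
If $cV$ is another such generator, then $Vc+c=1$, and evaluation at the extrema of $c$ gives $c=1$. Let $\gamma$ be the induced metric and $\chi=\frac12\cL_V\gamma$. Raychaudhuri's equation $V\tr\chi=\tr\chi-|\chi|^2$, evaluated at a minimum, gives $\tr\chi\geq0$. For any one-form $\alpha$ with $\alpha(V)=1$, the function $\tr\chi$ is the divergence of $V$ with respect to $\gamma+\alpha^2$. Hence $\tr\chi=0$, and then $\chi=0$. Thus \eqref{e3} holds for some $\omega$ with $\omega(V)=1$, and $R(X,Y)V=d\omega(X,Y)V$. Taking a trace gives $d\omega(V,X)=\Ric(X,V)=0$. So $V$ is a unit Killing field of $\sigma=\gamma+\omega^2$. If \eqref{e4} failed, the lower sign would hold in \eqref{lapse}. Nearby level sets of $t$ would then be compact Lorentzian manifolds, and these contain closed timelike curves.
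\end{proof}

Let $g$ satisfy \eqref{e2} on $\{0\}\times\cH$, and suppose that $g(\partial_t,\cdot)|_{T\cH}$ is invariant and takes the value $-1$ on $V$. Koszul's formula gives $g(\nabla_XV,Y)=0$ and $2g(\nabla_XV,\partial_t)=-\partial_tg(V,X)$ on $\cH$. Hence
\begin{equation}\label{koszul}
\eqref{e3}\iff \partial_tg(V,X)\big|_{t=0}=2\omega(X)\, .
\end{equation}
Call $g$ \emph{adapted} if
$$
(g-g_0)(X,\cdot)=O(t)\quad\text{and}\quad(g-g_0)(V,X)=O(t^2)\, .
$$
An adapted metric satisfies \eqref{e2}--\eqref{e4}, has $\nabla t=-V$ on $\cH$, and obeys \eqref{lapse} with the upper sign.

Given a development, let $N$ be the null field along $\cH$ with $g(N,X)=-\omega(X)$. In the coordinates $(t,p)\mapsto\exp_p(tN)$ the metric is in \emph{null gauge}, that is, $g(\partial_t,\cdot)=-\omega$. By \eqref{koszul} it is adapted. This gauge is canonical. An isometry between two metrics in null gauge which fixes an open part of $\cH$ pointwise is the identity near that part. For the same reason the metric of a Killing development is invariant in null gauge.

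A \emph{flow box} is a chart $(v,x)$ of $\cH$ with $V=\partial_v$. In it $\omega=dv+\alpha_A(x)dx^A$ and $\gamma=\gamma_{AB}(x)dx^Adx^B$. Invariant tensors do not depend on $v$ and can be regarded as defined for all $v\in\bbr$. Introduce the global forms and the local Kruskal coordinates
$$
\theta^+=t\omega\, ,\quad\theta^-=dt-t\omega\, ,\qquad y=e^v\, ,\quad z=te^{-v}\, .
$$
With $\eta^y=dy+y\alpha$ and $\eta^z=dz-z\alpha$ one has
\begin{equation}\label{kruskal}
t=yz\, ,\quad\theta^+=z\eta^y\, ,\quad\theta^-=y\eta^z\, ,\quad\omega\theta^-=\eta^y\eta^z\, ,\quad g_0=\gamma-2\eta^y\eta^z\, ,
\end{equation}
and $\phi_s$ is the boost $(y,z)\mapsto(e^sy,e^{-s}z)$. A symmetric tensor is called \emph{regular} if it has the form
\begin{equation}\label{reg}
c_1+c_2\,\omega\theta^-+c_3\,\theta^++c_4\,\theta^-+c_5(\theta^+)^2+c_6(\theta^-)^2\, .
\end{equation}
Here $c_1$ is a symmetric two-tensor and $c_3,c_4$ are one-forms on $\cH$, all annihilating $V$, and $c_2,c_5,c_6$ are functions. All six are invariant and depend smoothly on $t$. Every invariant symmetric tensor which is $O(t^\infty)$ is regular.

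By \eqref{kruskal}, after extending the $c_i$ to $t<0$, a regular tensor is smooth near the corner $y=z=0$. A tensor is \emph{homogeneous of degree $j$} if it is regular and its components in the coframe $(\eta^y,\eta^z,dx^A)$ are homogeneous polynomials of degree $j$ in $(y,z)$. In \eqref{reg} this amounts to giving degree two to $t$, degree one to $\theta^\pm$ and degree zero to $\omega\theta^-$.

Conversely, let an invariant symmetric tensor be smooth at the corner of each flow box. A monomial $y^pz^q$ can occur in the Taylor series of a component only if
\begin{equation}\label{weight}
p-q=\#\{\text{indices }z\}-\#\{\text{indices }y\}\, .
\end{equation}
So the Taylor terms are homogeneous in the above sense. They do not depend on the flow box, since evaluation at $y=z=\sqrt t$ identifies them with the terms of the expansion in $t$ of the components with respect to $\omega$, $\theta^-$ and the forms on $\cH$ annihilating $V$.

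A \emph{regular metric} is a metric $g_0+k$, where $k$ is regular and has no terms of degree zero or one. Since $\theta^\pm(X)=O(t)$, regular metrics are adapted.

Finally, the completeness result uses the main theorem of Ringstr\"om \cite{Ri}, in the following weaker form for vanishing scalar field.
\begin{thm}[\cite{Ri}]\label{ring}
For $n\geq3$ there are $R,\varepsilon_0>0$ and $\ell\in\mathbb N$ with the following property. Let an $n$-dimensional initial data set for $\Ric(g)=ng$ have a chart onto the ball $B_R(0)$ in which both the metric and the second fundamental form are $\varepsilon_0$-close to $\delta_{ij}$ in $C^\ell$. Then all causal geodesics of the maximal globally hyperbolic development which start in $B_{R/4}(0)$ are future complete.
\end{thm}

\section{Formal and Hyperbolic Estimates}
Write $E(g)=\Ric(g)-\lambda g$. The formal theory is known for Killing horizons (\cite{KP,MS}). We need it in the class of regular metrics and, for uniqueness, without a Killing field, so proofs are included.

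\subsection{The Formal Problem - Existence}
\begin{prop}\label{formal}
Let $g_*$ be a regular metric for closed data. There are homogeneous tensors $k_j$ of degree $j$ such that, if $\varepsilon_j\to0$ fast enough, the regular metric
\begin{equation}\label{borel}
\hat g=g_*+\sum_{j\geq2}\zeta(t/\varepsilon_j)k_j
\end{equation}
satisfies $E(\hat g)=O(t^\infty)$. In a flow box, each $k_j$ is a universal smooth expression in finitely many derivatives of the coefficients of $g_*$ at $t=0$. It vanishes if $E(g_*)=0$.
\end{prop}
\begin{proof}
Let $r=|y|+|z|$. Suppose that $g=g_*+k_2+\dots+k_{j-1}$ satisfies $E(g)=O(r^{j-2})$ at the corner, which is no condition for $j=2$. Let $E_*$ be the term of degree $j-2$ of $E(g)$.

At the corner $g$ equals $-2\,dy\,dz+\gamma$ and the coframe equals $(dy,dz,dx^A)$. Freeze $x$, and let $\beta k=\dv k-\frac12d\tr k$ and
$$
(Lk)_{\mu\nu}=\partial_y\partial_zk_{\mu\nu}+\tfrac12\bigl(\partial_\mu(\beta k)_\nu+\partial_\nu(\beta k)_\mu\bigr)
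$$
be the Bianchi operator and the linearized Ricci operator of this constant metric, acting on tensors which depend on $(y,z)$ only. Let $k$ be homogeneous of degree $j$. All terms of $E(g+k)-E(g)$ are $O(r^{j-1})$ except those in which two derivatives in $(y,z)$ fall on $k$. Therefore
$$
E(g+k)=E_*+Lk+O(r^{j-1})\, .
$$
In the same way the leading term of the Bianchi identity for $g$ is $\beta E_*=0$. It remains to solve $Lk=-E_*$.

Let $j=2$. By \eqref{weight} the only components of $E_*$ are those with indices $AB$ and $yz$. For $k_{AB}=yz\,b_{AB}$ and $k_{yz}=yz\,c$ one finds $\beta k=-\frac12(\tr b)\,d(yz)$, and so
$$
(Lk)_{AB}=b_{AB}\, ,\qquad(Lk)_{yz}=c-\tfrac12\tr b\, ,
$$
the other components being zero. This determines $b$ and $c$.

Let $j\geq3$. Define $k$ by replacing each monomial $y^pz^q$ in $E_*$ with
$$
-\frac{y^{p+1}z^{q+1}}{(p+1)(q+1)}\, .
$$
Then $\partial_y\partial_zk=-E_*$, and hence $\partial_y\partial_z\beta k=0$. The one-form $\beta k$ is boost invariant and of degree $j-1\geq2$. By \eqref{weight} its monomials have $|p-q|\leq1$, so that $p,q\geq1$. None of these is annihilated by $\partial_y\partial_z$. Thus $\beta k=0$ and $Lk=-E_*$.

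In both cases $k_j=k$ is obtained from the coefficients \eqref{reg} of $E_*$ by a rule which does not depend on the flow box, so it is globally defined. The orders in $t$ of $k_j$ and of $E(g_*+k_2+\dots+k_j)$ tend to infinity with $j$. Borel's lemma completes the proof.
\end{proof}

\subsection{The Formal Problem - Uniqueness}
The use of a transport equation along the generators in the next proof goes back to Moncrief and Isenberg \cite{MI} (see also \cite{PR}).

\begin{prop}\label{funique}
Let $g$ and $\tilde g$ be developments of the same data in null gauge. If the data are closed, or if both metrics are invariant, then $h=\tilde g-g=O(t^\infty)$.
\end{prop}
\begin{proof}
We have $h(\partial_t,\cdot)=0$, and we show by induction that
\begin{equation}\label{ind}
h=O(t^m)\, ,\qquad h(V,\cdot)=O(t^{m+1})\, .
\end{equation}
For $m=1$ this holds because both metrics are adapted. Assume \eqref{ind}. Let $S$ be the coefficient of $t^m$ in $h$ and $B$ that of $t^{m+1}$ in $h(V,\cdot)$. Both are tensors on $\cH$, and $S(V,\cdot)=0$.

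Take a flow box with $\gamma_{AB}(0)=\delta_{AB}$ and use the dilations
$$
\delta_\varepsilon(t,v,x)=(\varepsilon^2t,v,\varepsilon x)\, ,\qquad g_\varepsilon=\varepsilon^{-2}\delta_\varepsilon^*g\, ,\qquad h_\varepsilon=\varepsilon^{-2}\delta_\varepsilon^*h\, .
$$
As $\varepsilon\to0$, both $g_\varepsilon$ and $g_\varepsilon+h_\varepsilon$ converge locally smoothly to the flat metric $-2\,dv\,dt+2t\,dv^2+dx^2$. Moreover
$$
\int_0^1\Ric'(g_\varepsilon+sh_\varepsilon)\,h_\varepsilon\,ds=\varepsilon^2\lambda h_\varepsilon\, .
$$
So any smooth limit of $\varepsilon^{-j}h_\varepsilon$ solves the linearized vacuum equations at the flat metric.

For $j=2m$ the limit is
$$
t^mS_{AB}(v,0)\,dx^Adx^B+t^{m+1}B_v(v,0)\,dv^2\, .
$$
The $AB$ equations say that $t^mS_{AB}$ is annihilated by the wave operator $-2\partial_t\partial_v-2\partial_t\,t\,\partial_t$. This means that $\partial_vS_{AB}+mS_{AB}=0$. The center of the box is arbitrary, so $\cL_VS=-mS$ on $\cH$. If $S$ is invariant, then $S=0$. If $\cH$ is compact, the same follows by evaluating $V|S|_\sigma^2=-2m|S|_\sigma^2$ at a maximum. Next, the metric $-2\,dv\,dt+\rho(t,v)\,dv^2+dx^2$ has scalar curvature $\partial_t^2\rho$. The trace of the linearized equations therefore gives $B_v=0$ everywhere.

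We can now take $j=2m+1$. The limit is $2\pi_A\,dx^A$ with $\pi_A=t^{m+1}B_A(v,0)\,dv$. The mixed components of the linearized equations are $\dv d\pi_A=0$ on the $(t,v)$-plane. Since $dt\wedge dv$ is the area form, $t^mB_A(v,0)$ is constant, and hence zero. Thus $S=0$ and $B=0$, which is \eqref{ind} for $m+1$.
\end{proof}

\subsection{The Hyperbolic Problem}
Let the data be closed and $M_T=[0,T]\times\cH$. Denote by $D$, $\langle\cdot,\cdot\rangle$ and $|\cdot|$ the connection, inner product and norm of $dt^2+\sigma$, and by $D'$ the part of $D$ tangent to $\cH$. For a Lorentzian metric $G$ on $M_T$ put
$$
a=-G^{-1}(dt,dt)\, ,\qquad Z=-\nabla t\, ,\qquad P=G^{\mu\nu}D_\mu D_\nu\, ,
$$
where $\nabla$ refers to $G$. Call $G$ \emph{$K$-admissible} if $T\leq K$ and
$$
|G|+|G^{-1}|+|DG|\leq K\, ,\qquad K^{-1}t\leq a\leq Kt\, ,\qquad|da-2\,dt|\leq Kt\, .
$$
By \eqref{lapse}, an adapted metric is admissible for small $T$. For a tensor field $u$ define
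\begin{gather*}
q=G^{\mu\nu}\langle D_\mu u,D_\nu u\rangle\, ,\qquad Q_{\mu\nu}=\langle D_\mu u,D_\nu u\rangle-\tfrac12qG_{\mu\nu}\, ,\\
J=-Q(Z,\cdot)^\sharp+|u|^2\partial_t\, ,\qquad e[u]=dt(J)=Q(Z,Z)+|u|^2\, .
\end{gather*}
The next two lemmas are versions of the energy estimate and the unique continuation result of \cite{P}. Only one derivative of the metric enters the constants, which is what the quasilinear problem requires.

\begin{lem}\label{energy}
Let $G$ be $K$-admissible and $e=e[u]$. For $t>0$,
\begin{gather}
|u|^2+|D_Zu|^2+t|D'u|^2+t^2|Du|^2\leq Ce\, ,\label{coer}\\
|J|\leq Ce/t\, ,\qquad|\dv_GJ|\leq Ce/t+C|Pu|\,e^{1/2}\, ,\label{divJ}
\end{gather}
where $C$ depends only on $K$, the type of $u$, and a bound for the curvature of $\sigma$.
\end{lem}
\begin{proof}
Let $\bar q$ be the square of $D'u$ in the metric induced by $G$ on a slice. That metric is at most $K\sigma$, so $|D'u|^2\leq K\bar q$. Since $Z$ is normal to the slices and $G(Z,Z)=-a$,
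$$
q=\bar q-a^{-1}|D_Zu|^2\, ,\qquad2Q(Z,Z)=|D_Zu|^2+a\bar q\, .
$$
In particular $|q|\leq Ce/t$. Write $\partial_t=a^{-1}Z+Y$. Then $Y$ is tangent to the slices and $G(Y,Y)=G(\partial_t,\partial_t)+a^{-1}\leq C/t$. Hence $|D_tu|^2\leq Ce/t^2$, and \eqref{coer} follows. So does the bound for $J$.

Up to the Hessian term, $\dv_GJ$ is bounded by
$$
C\bigl(|Pu|+|Du|\bigr)|D_Zu|+C|u||Du|+C|u|^2+C|q|\, ,
$$
which is at most the right-hand side of \eqref{divJ}. The Hessian term is $W^{\mu\nu}\langle D_\mu u,D_\nu u\rangle$ with $W^{\mu\nu}=\nabla^\mu\nabla^\nu t$. By admissibility,
$$
W(dt,\cdot)=-\tfrac12\nabla a=Z+O(t)\, ,\qquad W(dt,dt)=O(t)\, .
$$
Splitting $Du=dt\otimes D_tu+D'u$, this term is therefore bounded by
$$
C\bigl(|D_tu||D_Zu|+t|Du|^2+|D'u|^2\bigr)\leq Ce/t\, .\qedhere
$$
\end{proof}

Write the volume density of $G$ as $dt\,d\nu_t$. Then $\nu_t$ is uniformly comparable to the volume of $\sigma$, and for any Lipschitz weight $w$
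\begin{equation}\label{id}
\frac d{dt}\int_\cH w\,e[u]\,d\nu_t=\int_\cH\bigl(w\dv_GJ+dw(J)\bigr)\,d\nu_t\, .
\end{equation}

\begin{lem}\label{unique}
Let $G$ be admissible and $u=O(t^\infty)$.
\begin{itemize}
\item[(i)] If $|Pu|\leq C(|u|+|Du|)$ on $M_T$, then $u=0$.
\item[(ii)] Let $G$ also be adapted and let $\psi$ be an invariant function on $\cH$. If the inequality holds on $[0,T]\times\{\psi<0\}$, then $u$ vanishes near $\{0\}\times\{\psi<0\}$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\cE(t)=\int w\,e[u]\,d\nu_t$. For (i) take $w=1$. Lemma \ref{energy} gives $\cE'\leq C\cE/t$. So $t^{-C}\cE$ is non-increasing, and it tends to zero at $t=0$.

For (ii) let $\varphi=\psi+b\sqrt t$. Since $\nabla t=-V$ on $\cH$, one has $G^{-1}(dt,d\psi)=O(t)$. For large $b$ it follows that
$$
G^{-1}(d\varphi,d\varphi)\leq C+Cb-b^2/(4K)<0\, ,\qquad G^{-1}(d\varphi,dt)<0\, .
$$
Thus $-\nabla\varphi$ is timelike with the orientation of $Z$, and
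$$
d\varphi(J)=Q(Z,-\nabla\varphi)+|u|^2\partial_t\varphi\geq0\, .
$$
Take for $w$ a smooth non-increasing function of $\varphi$ which is positive exactly where $\varphi<0$. Then $dw(J)\leq0$, and the argument for (i) gives $u=0$ on $\{\varphi<0\}$.
\end{proof}

Consider now the quasilinear system
\begin{equation}\label{ql}
G(u)^{\mu\nu}D_\mu D_\nu u=F(u,Du)+f\, .
\end{equation}
The metric $G(u)$ and the tensor $F(u,Du)$ depend smoothly on the base point and on $(u,Du)$ in a ball about zero.

\begin{thm}\label{qlthm}
Let $G(0)$ be $K$-admissible on $M_T$, $F(0,0)=0$ and $f=O(t^\infty)$. Then \eqref{ql} has a solution $u=O(t^\infty)$ on $M_{T'}$ for some $T'\in(0,T]$.

Consider a family of such problems with the same $T$, $K$ and ball. Assume uniform bounds for each derivative of $G$, of $F$ and of the curvature of $\sigma$, and a uniform positive lower bound for the injectivity radius. If $f\to0$ in every $C^\ell$ along the family, then eventually $T'=T$, and $u\to0$ in every $C^\ell$.
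\end{thm}
\begin{proof}
All constants depend only on the bounds listed. For $p\in\cH$ let $w_p=\exp(-c\operatorname{dist}(p,\cdot))$. By volume comparison $c$ can be chosen so that $\int w_p\leq C$. Define norms on the slices by
$$
\|u\|_{\ell,p}^2=\sum_{j\leq\ell}\int_\cH w_p|D^ju|^2\, ,\qquad\|u\|_\ell=\sup_p\|u\|_{\ell,p}\, .
$$
They include time derivatives, and $\sup_\cH|D^ju|\leq C\|u\|_{j+n}$.

Replace $f$ by $f_\varepsilon=(1-\zeta(t/\varepsilon))f$. By Taylor's formula,
\begin{equation}\label{feps}
\|f_\varepsilon\|_\ell(t)\leq Ct^m\|f\|_{C^{\ell+m}}\quad\text{for all }\ell,m\, ,
\end{equation}
uniformly in $\varepsilon$. Let $u=u_\varepsilon$ be the solution which vanishes for $t\leq\varepsilon$. For $t>0$ the slices are compact and spacelike, so this is an ordinary Cauchy problem. Its solution continues as long as $G(u)$ is admissible and $u$ is small in $C^2$.

Put $\ell_0=2n+2$ and make the bootstrap assumption
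\begin{equation}\label{boot}
\|u\|_{\ell_0}(t)\leq\delta t^2\, .
\end{equation}
For a fixed small $\delta$ it implies that $u$ is small in $C^2$ and that $G(u)$ is $2K$-admissible. Let $P$ and $e$ refer to $G(u)$, and let $j\leq\ell$ with $\ell\geq\ell_0$. Since $F(0,0)=0$, the difference $PD^ju-D^jf_\varepsilon$ is a sum of bounded functions times non-empty products of factors $D^iu$ with $i\leq\ell+1$. In each product at most one factor has $i>\lfloor\ell/2\rfloor+1$. The others are bounded pointwise by $C\|u\|_\ell$, because $\lfloor\ell/2\rfloor+1+n\leq\ell$. Hence
$$
\|PD^ju\|_{0,p}\leq C_\ell\|u\|_{\ell+1,p}+\|f_\varepsilon\|_\ell\, ,
$$
where $C_\ell$ depends also on $\sup_t\|u\|_\ell$.

Let $\cE=\sum_{j\leq\ell}\int w_p\,e[D^ju]\,d\nu_t$. By \eqref{coer}, $\|u\|_{\ell+1,p}\leq C\cE^{1/2}/t$. Since $|dw_p|\leq cw_p$, \eqref{divJ} and \eqref{id} give
$$
\cE'\leq C_\ell\,\cE/t+C\|f_\varepsilon\|_\ell\,\cE^{1/2}\, .
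$$
Integrate from $t=\varepsilon$, where $\cE=0$, and use \eqref{feps}. For every $m$ which is large compared with $C_\ell$,
\begin{equation}\label{apriori}
\|u\|_{\ell+1}(t)\leq\frac Ct\int_0^t\Bigl(\frac ts\Bigr)^{C_\ell}\|f_\varepsilon\|_\ell(s)\,ds\leq C_{\ell,m}\,t^m\|f\|_{C^{\ell+m}}\, .
\end{equation}
Take $\ell=\ell_0$ and fix such an $m\geq3$. Then \eqref{apriori} improves \eqref{boot} on an interval $[0,T']$ independent of $\varepsilon$, and $T'=T$ if $\|f\|_{C^{\ell_0+m}}$ is small. By induction on $\ell$, \eqref{apriori} holds on the same interval for all $\ell\geq\ell_0$. A subsequence of $(u_\varepsilon)$ therefore converges in $C^\infty(M_{T'})$. The limit solves \eqref{ql} and satisfies \eqref{apriori}, which gives both claims.
\end{proof}

\section{The Eikonal Equation}
To recover the data from the interior of a development, a time function is needed which does not refer to the horizon. It is obtained by solving $g^{-1}(d\tau,d\tau)=-1$ along the geodesics issuing from the corners of the flow boxes.

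\begin{thm}\label{eik}
Let $g$ be a regular metric for closed data. There is a diffeomorphism $\Xi$ between neighborhoods of $\cH$ in $[0,\infty)\times\cH$, equal to the identity on $\cH$ and commuting with $\phi_s$, such that
$$
\Psi(\tau,p)=\Xi\bigl(\tau^2/2,\phi_{\log\tau}(p)\bigr)
$$
satisfies
\begin{equation}\label{sync}
\Psi^*g=-d\tau^2+g_\tau\, ,\qquad g_\tau=\gamma+O(\tau^2)\, ,\qquad g_\tau(V,\cdot)=\tau^2\omega+O(\tau^4)\, ,
\end{equation}
where $g_\tau$ is a family of Riemannian metrics on $\cH$.
\end{thm}
\begin{proof}
In a flow box, extend $g$ across the corner as in Section 2, and let
$$
\Xi(y,z,x)=\exp_{(0,0,x)}(y\partial_y+z\partial_z)
$$
be the normal exponential map of the corner. Its differential there is the identity, and it commutes with boosts. Hence it is defined, and is a local diffeomorphism, for $y>0$ and small $|yz|$. Since $\nabla_VV=V$, the generators of $\cH$ are affinely parametrized by $y$. So $\Xi$ is the identity on $\cH$, and it preserves the side $t>0$. In particular the geodesics used for $t\geq0$ do not depend on the extension of $g$.

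A change of flow box has the form $v'=v+\rho(x)$, $x'=x'(x)$. Then $y'=e^\rho y$ and $z'=e^{-\rho}z$, which is linear in $(y,z)$. The local maps therefore agree for small $t$, and by compactness they define the required diffeomorphism.

The radial field is $y\partial_y+z\partial_z=V+2t\partial_t$, and the Gauss lemma gives
$$
\Xi^*g\,(V+2t\partial_t,\cdot)=-d(yz)=-dt\, .
$$
The map $(\tau,p)\mapsto(\tau^2/2,\phi_{\log\tau}(p))$ sends $\tau\partial_\tau$ to this field. This proves the form of $\Psi^*g$. By invariance, $g_\tau$ is the restriction of $\Xi^*g$ to the slice $t=\tau^2/2$. The Gauss lemma also shows that $\Xi^*g(V,\partial_t)=-1$ on $\cH$. So \eqref{koszul} applies to $\Xi^*g$, and the two expansions follow.
\end{proof}

Suppose that $g$ also solves \eqref{e1}. Then $(0,T)\times\cH$ is globally hyperbolic for small $T$. Indeed, $t$ has timelike gradient, and on each compact slab $[t_1,t_2]\times\cH$ causal curves parametrized by $t$ have bounded speed. Orient time by $t$ and let $\cM$ be the maximal globally hyperbolic development (\cite{CBG}). The \emph{cosmological time} $\tau_c(q)$ is the supremum of the lengths of the past directed causal curves in $\cM$ starting at $q$ (\cite{AGH}).

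\begin{cor}\label{cosm}
For small $\tau_0$ one has $\{\tau_c<\tau_0\}=\Psi\bigl((0,\tau_0)\times\cH\bigr)$, and $\tau_c=\tau$ on this set.
\end{cor}
\begin{proof}
The set $\Sigma=\Psi(\{\tau_0\}\times\cH)$ is a compact Cauchy surface of $\cM$. Any $q\in I^-(\Sigma)$ is joined to it by a maximizing normal geodesic, which starts as a $\tau$-line. Along it $V$ is a normal $\Sigma$-Jacobi field, and $g_\tau(V,V)\to0$. If the geodesic reaches length $\tau_0$, it has a focal point there and does not maximize beyond it. So $q$ has distance at most $\tau_0$ from $\Sigma$. The same holds for points of $I^-(q)$, so the inequality is strict. Thus $I^-(\Sigma)=\Psi((0,\tau_0)\times\cH)$. By \eqref{sync}, $\tau_c=\tau$ on this set and $\tau_c\geq\tau_0$ on $J^+(\Sigma)$.
\end{proof}

\section{Existence Result}
The Einstein equations are brought to the form \eqref{ql} by the wave map gauge. For a background metric $\hat g$ let
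$$
\Upsilon^\kappa=g^{\mu\nu}\bigl(\Gamma^\kappa_{\mu\nu}(g)-\Gamma^\kappa_{\mu\nu}(\hat g)\bigr)\, .
$$
It vanishes exactly when the identity is a wave map from $g$ to $\hat g$. With $g=\hat g+u$, the reduced equation
\begin{equation}\label{red}
\Ric(g)-\lambda g-\tfrac12\cL_\Upsilon g=0
\end{equation}
has the form \eqref{ql}, with $G(u)=\hat g+u$, $F(0,0)=0$ and $f=2E(\hat g)$.

\begin{thm}\label{main}
Let $n\geq2$, $\lambda\in\bbr$, and let $(\cH,\sigma,V)$ be a smooth data set.
\begin{itemize}
\item[(i)] It has a Killing development, and any two Killing developments are equivalent.
\item[(ii)] If it is closed, any two developments are equivalent. They are represented by a regular metric on $[0,T)\times\cH$. If this metric is extended smoothly to $t>-\delta$, with $\delta$ small, then $\cH$ is the past Cauchy horizon of the slices $t=const>0$.
\end{itemize}
\end{thm}
\begin{proof}
\emph{Existence for closed data.} Take $\hat g$ from Proposition \ref{formal}, with $g_*=g_0$. Theorem \ref{qlthm} gives a solution $g=\hat g+u$ of \eqref{red} with $u=O(t^\infty)$, and $g$ is admissible. The Bianchi identity turns \eqref{red} into
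$$
\Box_g\Upsilon+\Ric(\Upsilon,\cdot)^\sharp=0\, .
$$
Since $\Upsilon=O(t^\infty)$, Lemma \ref{unique}(i) gives $\Upsilon=0$. So $g$ solves \eqref{e1}. The flow $\phi_s$ preserves $\hat g$ and hence \eqref{red}. Therefore $\cL_Vu=O(t^\infty)$ solves the linearized, homogeneous equation, and it vanishes by the same lemma. Thus $g$ is a regular metric and a Killing development.

It was seen in Section 4 that the region $t>0$ is globally hyperbolic. In an extension, \eqref{lapse} shows that the slices $t=const<0$ are timelike. Through each point with $t\leq0$ there is then an inextendible causal curve on which $t$ is constant. So the domain of dependence of a positive slice is $\{t>0\}$, and $\cH$ is its past boundary.

\emph{Uniqueness for closed data.} Put two developments $g,\tilde g$ in null gauge. By Proposition \ref{funique}, $\tilde g-g=O(t^\infty)$. Extend $g$ smoothly to small negative $t$. We look for a wave map from $\tilde g$ to $g$ of the form $\Phi(p)=\exp_p\xi(p)$, where $\exp$ refers to $dt^2+\sigma$. The equation for the vector field $\xi$ has the form \eqref{ql} with $G=\tilde g$. Its source is, up to sign, the tension field of the identity, which is $O(t^\infty)$. Theorem \ref{qlthm} gives a solution $\xi=O(t^\infty)$.

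Then $\Phi$ is a diffeomorphism between neighborhoods of $\cH$ in $\{t\geq0\}$, and $g'=\Phi_*\tilde g$ satisfies $g'-g=O(t^\infty)$. With $g$ as the background, $\Upsilon$ vanishes for $g'$. So $u=g'-g$ solves \eqref{ql} with $f=0$, and
\begin{equation}\label{diff}
|g'^{\mu\nu}D_\mu D_\nu u|\leq C(|u|+|Du|)\, .
\end{equation}
By Lemma \ref{unique}(i), $u=0$. This proves (ii), and (i) for closed data.

\emph{General data.} Let $p\in\cH$ be the center of a flow box, and let $\vartheta(x)$ be a cut-off with small support which equals one near $x=0$. On the torus $\bbr^n/\mathbb Z^n$ consider the closed data
$$
V=\partial_v\, ,\qquad\check\omega=dv+\vartheta\alpha\, ,\qquad\check\gamma=\vartheta\gamma+(1-\vartheta)\,dx^2\, .
$$
They agree with the given data near $p$. Their development, in null gauge, is an invariant solution of \eqref{e1}--\eqref{e4} near $p$.

Let $g,\tilde g$ be any two invariant solutions in null gauge near $p$. By Proposition \ref{funique}, $\tilde g-g=O(t^\infty)$. Shrink the support of $\vartheta$ if necessary, and let $\check g_0$ be the metric \eqref{g0} of the torus data. The metrics
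$$
\check g_0+\vartheta(g-g_0)\, ,\qquad\check g_0+\vartheta(\tilde g-g_0)
$$
on the torus are adapted, differ by $O(t^\infty)$, and coincide with $g$ and $\tilde g$ where $\vartheta=1$. Construct $\Phi$ for this pair as above; that step did not use \eqref{e1}. Choose $\psi(x)$ with $\psi(0)<0$ and with $\{\psi\leq0\}$ in the interior of $\{\vartheta=1\}$. Then \eqref{diff} holds over $\{\psi<0\}$ for small $t$. By Lemma \ref{unique}(ii), $\Phi$ is an isometry near $p$. It fixes $\cH$ and both metrics are in null gauge, so $\tilde g=g$ near $p$.

This proves uniqueness in (i). It also shows that the local solutions have the same germ at every common point of $\cH$. Since $\cH$ is paracompact, they patch to an invariant solution on a neighborhood of $\cH$.
\end{proof}

Together with Lemma \ref{nec} this gives the classification.

\begin{cor}\label{class}
For each $n\geq2$ and $\lambda\in\bbr$, the germs of smooth solutions of \eqref{e1} on the globally hyperbolic side of a compact connected non-degenerate Cauchy horizon correspond bijectively, up to isometry, to the closed data sets. A closed connected manifold occurs as such a horizon if and only if it has a smooth circle action without fixed points.
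\end{cor}
\begin{proof}
Only the last claim remains. The closure of $\{\phi_s\}$ in the isometry group of $\sigma$ is a torus. Generators of circle subgroups are dense in its Lie algebra, and those close to $V$ vanish nowhere. Conversely, given a circle action with nowhere vanishing generator $V$, divide any invariant metric by the squared length of $V$.
\end{proof}

For closed data $\mathcal D=(\cH,\sigma,V)$ let $\cM(\mathcal D)$ be the maximal development of Section 4. By Theorem \ref{main} it depends only on $\mathcal D$ and $\lambda$. From now on isometries preserve the time orientation. A \emph{past horizon} of a spacetime is an isometry onto some $\cM(\mathcal D')$. Two past horizons are identified if the transition isometry extends smoothly to the boundaries.

\begin{thm}\label{two}
The spacetimes $\cM(\cH,\sigma,V)$ and $\cM(\cH',\sigma',V')$ are isometric if and only if there is a diffeomorphism $\Theta:\cH\to\cH'$ with $\Theta^*\sigma'=\sigma$ and $\Theta^*V'=\pm V$. Each of them has exactly two past horizons.
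\end{thm}
\begin{proof}
An isometry preserves the cosmological time and its gradient lines. By Corollary \ref{cosm} it equals $\Psi'\circ(\id\times\Theta)\circ\Psi^{-1}$ for small $\tau$, where $\Theta^*g'_\tau=g_\tau$. Let $\tau\to0$ in \eqref{sync}. First $\Theta^*\gamma'=\gamma$, so that $\Theta^*V'=cV$ for a function $c$. Next, the limit of $\tau^{-2}g_\tau(cV,\cdot)$ gives $\Theta^*\omega'=c\,\omega$. Evaluating on $\Theta^*V'$ yields $c^2=1$. Hence $\Theta^*\sigma'=\sigma$ and $\Theta^*V'=\pm V$.

If $c=1$, then $\Theta$ intertwines the flows. The isometry equals $\Xi'\circ(\id\times\Theta)\circ\Xi^{-1}$ and is smooth up to the boundary. If $c=-1$, it maps the Killing field $V$ to $-V'$. A smooth extension would contradict the uniqueness of the generator in Lemma \ref{nec}. So past horizons are distinguished exactly by the sign $c$.

It remains to see that $c=-1$ occurs. Let $\theta'^\pm$ be the forms belonging to the data $(\cH,\sigma,-V)$, and for $t>0$ let
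$$
I(t,p)=\bigl(t,\phi_{-\log t}(p)\bigr)\, .
$$
Since $I^*\omega=\omega-dt/t$, one has $I^*\theta'^\pm=\theta^\mp$. The map $I$ preserves $t$ and the coefficients in \eqref{reg}, and $\omega\theta^-=\theta^+\theta^-/t$. So if $g$ is a regular solution for $(\cH,\sigma,V)$, then $I_*g$ extends to a regular solution for $(\cH,\sigma,-V)$. The resulting isometry of the maximal developments has $c=-1$. Together with Theorem \ref{main}(ii), this also proves the sufficiency in the first claim.
\end{proof}

The uniformity of Theorem \ref{qlthm} yields a global result with no smallness assumption on the horizon geometry at fixed scale.

\begin{thm}\label{complete}
Let $n\geq3$ and let $\mathcal D$ be a closed data set. There is $\lambda_0$ such that $\cM(\mathcal D)$ is future causally geodesically complete for all $\lambda\geq\lambda_0$.
\end{thm}
\begin{proof}
Write $\lambda=n\mu^2$. Multiplying the metric by $\mu^2$ reduces the problem to $\Ric(g)=ng$ with the data $\sigma_\mu=\mu^2\gamma+\omega^2$ and $V$. Put
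$$
r=1+\frac{nt}2\, ,\qquad\rho=\frac4{n^2}\bigl(r^2-r^{2-n}\bigr)=2t+O(t^2)\, .
$$
The planar Kottler metric
$$
g_\infty=-2\,dv\,dt+\rho\,dv^2+r^2dx^2
$$
solves $\Ric(g_\infty)=ng_\infty$. Its slices $t=const>0$ are flat, with constant principal curvatures
$$
\frac{n\sqrt\rho}{2r}\quad\text{and}\quad\frac{n}{4\sqrt\rho}\,\frac{d\rho}{dr}\, .
$$
Both tend to one as $t\to\infty$.

By compactness, every $p\in\cH$ is the center of a flow box of fixed size with $|v|<v_0$ and $\gamma_{AB}(0)=\delta_{AB}$, in which the data have uniformly bounded derivatives. Replace the coordinate $x$ by $\mu x$. On the boxes $\{|v|<v_0,\ |x|<1\}$ the tensors $\mu^2\gamma$ and $\omega$ then differ from $dx^2$ and $dv$ by $O(1/\mu)$ in every $C^\ell$, uniformly in $p$. In particular the metrics $\sigma_\mu$ satisfy the uniform bounds of Theorem \ref{qlthm}.

Take $R$ and $\varepsilon_0$ from Theorem \ref{ring}. Fix $T$, independently of $\mu$, so large that the following holds in the slice $t=T$ of $g_\infty$. The box contains the metric ball of radius $R$ about its center, and the second fundamental form is $\varepsilon_0/2$-close to the metric in orthonormal linear coordinates.

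Apply Proposition \ref{formal} to the regular metric
$$
g_*=-2\,\omega\,dt+\rho\,\omega^2+r^2\mu^2\gamma\, .
$$
In the boxes its coefficients differ from those of $g_\infty$ by $O(1/\mu)$. Hence each $\mu k_j$ is bounded in every $C^\ell$. The $\varepsilon_j$ in \eqref{borel} can therefore be chosen independently of $\mu$, and so that $\hat g-g_\infty=O(1/\mu)$ in every $C^\ell$ on $[0,T]$ times each box. Both metrics have $a=2t+O(t^2)$, so the two functions $a$ differ by $O(t^2/\mu)$ and their differentials by $O(t/\mu)$. Thus $\hat g$ is admissible on $M_T$ with a fixed constant for large $\mu$. Moreover $E(\hat g)=O(t^\infty)$, and $E(\hat g)\to0$ in every $C^\ell$ as $\mu\to\infty$.

By the second part of Theorem \ref{qlthm}, for large $\mu$ equation \eqref{red} has a solution $g=\hat g+u$ on all of $M_T$, and $u\to0$ in every $C^\ell$. As in the proof of Theorem \ref{main}, $g$ is a development. The slice $t=T$ is a Cauchy surface of its maximal development. For large $\mu$, the hypothesis of Theorem \ref{ring} holds in a chart centered at any given point of this slice. Every inextendible causal geodesic meets the slice, and is therefore future complete.
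\end{proof}

\begin{rem}
To our knowledge, Theorem \ref{main} is the first existence theorem for exact solutions with arbitrary smooth horizon data. Solvability within a single flow box can also be obtained from the characteristic problem on a bifurcate horizon (\cite{Re,FRW,MPS}), and the Killing field implied by (ii) is that of \cite{PR}. Degenerate horizons are not treated. Nor is anything claimed about the field equations behind the horizon, where $V$ is timelike and where, for static metrics, they force the data to be analytic (\cite{C05}).
\end{rem}

\end{document}
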